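# Limits of ∂∂̄-manifolds: loss of strongly Gauduchon metrics, and arbitrary zigzags

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angella and Kasuya showed that the ∂∂̄-lemma is not closed under holomorphic deformations. We construct a family of simply connected ∂∂̄-threefolds with trivial canonical bundle whose limit contains a null-homologous Hopf surface. This limit is not even strongly Gauduchon, contrary to a statement of Popovici. We also show that limits of ∂∂̄-manifolds can have nonzero Frölicher differentials on any page, and that the ∂∂̄-lemma can be lost while all Hodge numbers stay constant. Every finite-dimensional double complex occurs, up to a shift, in such a limit.

## 1. Known and new results

A *family* is a proper holomorphic submersion over a disc $\Delta$ with connected fibres $X_t$. We shrink $\Delta$ freely. A Hermitian form $h$ on an $n$-fold is *strongly Gauduchon* (sG) if $\partial h^{n-1}$ is $\bar\partial$-exact. Compact balanced manifolds and compact $\partial\bar\partial$-manifolds carry sG metrics [P2].

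### Previous results

- Eastwood and Singer [ES] showed that $E_1$-degeneration of the Frölicher spectral sequence is not closed.
- Angella and Kasuya [AK] found a family of $\partial\bar\partial$-manifolds whose limit, the parallelizable Nakamura threefold, has $E_1\ne E_\infty$. This limit is still balanced, and it has $E_2=E_\infty$ and pure de Rham cohomology [KS].
- The strongest metric refinement I know is due to Fino, Otal and Ugarte [FOU, §5]. Their limit of $\partial\bar\partial$-manifolds is not balanced, but it is still sG.
- Ceballos, Otal, Ugarte and Villacampa [COUV, Theorem 5.9] found a non-sG limit of balanced manifolds. Bigalke and Rollenske [BR] found manifolds of dimension $4r-2$ with $d_r\neq0$. These examples are non-toral nilmanifolds. They are not formal, so they are not limits of $\partial\bar\partial$-manifolds.
- Popovici [P1, Proposition 4.1] states that **every** limit of $\partial\bar\partial$-manifolds is sG. The statement is repeated in [P2], [P3] and [FOU].

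### New results

**Theorem A.** *There is a family of simply connected compact complex threefolds with trivial canonical bundle such that:*

1. *$X_t$ satisfies the $\partial\bar\partial$-lemma for every $t\ne0$;*
2. *$X_0$ contains a smooth Hopf surface that is homologous to zero.*

*In particular $X_0$ has no strongly Gauduchon metric, and $E_1(X_0)\neq E_\infty(X_0)$.*

This implies both non-closedness statements of [AK], and it is a counterexample to [P1, Proposition 4.1]. Since $b_5(X_0)=0$, it is compatible with the weaker "$E_r$-sG" conclusion of [P3, Theorem 1.5]. It makes no claim about limits of Kähler or Moishezon manifolds.

**Theorem B.** *For every $r\ge1$ there is a family of manifolds of dimension $3r$ with trivial canonical bundle such that $X_t$ satisfies the $\partial\bar\partial$-lemma for $t\neq0$, while*
$$d_r:E_r^{1,2r-1}(X_0)\longrightarrow E_r^{r+1,r}(X_0)$$
*is nonzero.*

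For $r=1$ this is the family of [AK], up to base change.

**Theorem C.** *There is a family of threefolds with constant Hodge numbers, all with $E_1=E_\infty$, such that $X_t$ satisfies the $\partial\bar\partial$-lemma exactly when $t\ne0$.*

Write $A(X)$ for the double complex of smooth forms, and $[a,b]$ for translation by the bidegree $(a,b)$.

**Corollary D.** *For every finite-dimensional complex double complex $D$ there are an integer $m$ and a family such that $X_t$ satisfies the $\partial\bar\partial$-lemma for $t\neq0$ and $D[m,m]$ is a direct summand of $A(X_0)$.*

The dimension in Theorems A and C is the least possible, because a compact surface satisfies the $\partial\bar\partial$-lemma exactly when $b_1$ is even.

**Related ideas.** The inner piece in §3 is a local version of the elliptic bundles over K3 surfaces in [GP]. Step 2 of §4 is a form of the isomonodromy argument for generic stability; compare [H]. The twist in §5 generalizes the type of complex structure used in [FOU]. Liu and Rao [LR] recently found a $\partial\bar\partial$-threefold containing a surface bimeromorphic to a Hopf surface. That surface is necessarily homologically nontrivial.

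## 2. Tools

We use the following published facts.

**(F1)** [S1] A bounded double complex is a direct sum of squares and zigzags, with unique multiplicities. The zigzags of length $2r$ are counted by the ranks of $d_r$ in the two spectral sequences. The odd zigzags are indexed by triples $(p,q,k)$ and have multiplicity $\dim \mathrm{Gr}_F^p\mathrm{Gr}_{\bar F}^qH^k$. Up to translation, an odd zigzag is determined by $p+q-k$.

An *$E_1$-isomorphism* is a map that is bijective on $\partial$- and $\bar\partial$-cohomology. It preserves zigzag multiplicities and is bijective on Bott–Chern and de Rham cohomology. The map $A(X)\otimes A(Y)\to A(X\times Y)$ is an $E_1$-isomorphism.

**(F2)** [DGMS, 5.17 and 5.21] The following are equivalent:

- the $\partial\bar\partial$-lemma holds;
- all zigzags have length one;
- both spectral sequences degenerate at $E_1$, and $H^k=F^p\oplus\bar F^{k-p+1}$ for all $p,k$.

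**(F3)** [S2] The double complex of the blow-up of $X$ along a submanifold $Z$ of codimension $c$ is $E_1$-isomorphic to $A(X)\oplus\bigoplus_{i=1}^{c-1}A(Z)[i,i]$.

A *flat torus bundle* $Y\to B$ is the bundle associated with an action of $\pi_1(B)$ on a complex torus $T$ by holomorphic group automorphisms. Let $V$ be the local system with fibre $H^{1,0}(T)$.

**Lemma 1.** *The inclusion of the forms that are constant along the fibres,*
$$\bigoplus_{a,b}A\bigl(B,\textstyle\bigwedge^aV\otimes\bigwedge^b\bar V\bigr)[a,b]\hookrightarrow A(Y),$$
*is an $E_1$-isomorphism.*

*Proof.* Both sides are global sections of complexes of fine sheaves on $B$. Over a polydisc the bundle is a product, and the map is bijective on $\bar\partial$-cohomology by the Künneth formula. Hence it is so globally. Conjugation gives the statement for $\partial$. ∎

**Lemma 2.** *Let a finite group $G$ act on a compact complex threefold $Y$, and let $q:Y\dashrightarrow X$ be a dominant $G$-invariant meromorphic map to a compact complex threefold. If $A(Y)^G$ satisfies the $\partial\bar\partial$-lemma, so does $X$.*

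*Proof.* Put $K(X)=\ker\bigl(\bigoplus H^{p,q}_{BC}(X)\to H_{dR}(X)\bigr)$. We know $K(Y)^G=0$ and must show $K(X)=0$. Pullback by a generically finite surjective holomorphic map $f$ is injective on $K$, because $f_*f^*=\deg f$.

By Hironaka's theorem there is a composition $p:Y_1\to Y$ of blow-ups of points and smooth curves such that $q_1=qp$ is holomorphic. By (F3), $\dim K(Y_1)=\dim K(Y)$. So $p^*:K(Y)\to K(Y_1)$ is bijective.

Let $\kappa\in K(X)$ and write $q_1^*\kappa=p^*a$. Given $g\in G$, choose a smooth modification $p':Y_2\to Y_1$ such that $g'=p^{-1}gpp'$ is holomorphic. Since $q_1g'=q_1p'$,
$$(pp')^*g^*a=g'^*q_1^*\kappa=p'^*q_1^*\kappa=(pp')^*a .$$
So $a$ is invariant. Hence $a=0$ and $\kappa=0$. ∎

## 3. The family of Theorem A

Put $\omega=e^{2\pi i/3}$, $\Lambda=\mathbb Z[\omega]$ and $E=\mathbb C/\Lambda$. The threefolds will fibre over $\mathbb P^1$, with coordinate $s$. We glue an inner piece over $|s|<2$, with upper triangular monodromy, to an outer piece over $|s|>1$, with lower triangular monodromy.

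Identify $E$ with the cubic $y^2=x^3+1$. A family $y^2=x^3+g$ is a flat $E$-bundle where $g\ne0$. Its monodromy around a zero of order $k$ is $\zeta^k$, for a fixed primitive sixth root of unity $\zeta$.

### 3.1 Principal bundles from divisors

Let $\mathfrak D=\sum c_jD_j$ be a divisor with coefficients $c_j\in\Lambda$ on a complex manifold, and let $g_{j\alpha}$ be local equations of $D_j$. The transition functions
$$w_\alpha-w_\beta=\sum_j\frac{c_j}{2\pi i}\log\frac{g_{j\alpha}}{g_{j\beta}}\pmod\Lambda$$
define a holomorphic principal $E$-bundle. The construction is additive in $\mathfrak D$, and the Chern class is $\sum c_j[D_j]\in H^2(\,\cdot\,,\Lambda)$. Off the support of $\mathfrak D$, the bundle is trivialized by the $E$-valued function
$$\varphi=w_\alpha-\sum_j\frac{c_j}{2\pi i}\log g_{j\alpha}.\tag{1}$$

### 3.2 The inner piece

Over $|s|<2$, $|t|<1$, consider the projective cubics
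$$y^2=x^3+s^2-t^3 .$$
With $f_k=x-\omega^kt$, the equation reads $(y-s)(y+s)=f_0f_1f_2$. The only singular point of the total space is the origin, which is an $A_2$ point of the surface $t=0$.

Let $\mathcal S$ be the standard simultaneous resolution. Over the affine part it has three charts with coordinates $(a_j,b_j,t)$, $j=0,1,2$, where
$$a_j=\frac{y-s}{\prod_{k<j}f_k},\qquad b_j=\frac{y+s}{\prod_{k>j}f_k},\qquad a_jb_j=f_j .$$
The function $t$ is a submersion on $\mathcal S$; call its fibres $S_t$. Let $p$ be the projection of $\mathcal S$ to the $(s,t)$-domain, and $O$ the section at infinity. On $S_0$ the exceptional $(-2)$-curves are
$$C_1=\{a_0=0\}\cup\{b_1=0\},\qquad C_2=\{a_1=0\}\cup\{b_2=0\}.$$
Put $P=\{a_2=0\}\subset S_0$.

Let $P_k\subset\mathcal S$ be the strict transform of the section $(x,y)=(\omega^kt,s)$. In chart $j$ it is empty for $j<k$, has equation $a_j=0$ for $j=k$, and has equation $f_k=0$ for $j>k$. Hence
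$$P_0|_{S_0}=P+C_1+C_2,\qquad P_1|_{S_0}=P+C_2,\qquad P_2|_{S_0}=P .$$

Let $\pi:\mathcal U\to\mathcal S$ be the principal $E$-bundle of $\mathfrak D=P_0+\omega P_1+\omega^2P_2$. Then
$$\mathfrak D|_{S_0}=C_1+(1+\omega)C_2.\tag{2}$$
Since $O$ misses the $P_k$, the equation $\varphi=0$ lifts $O$ to $\mathcal U$. We call this lift the zero section.

**Lemma 3.** *The bundle $\mathcal U$ is trivial over $p^{-1}(N)$ in each of these cases:*

*(a) $N$ is a small polydisc disjoint from $\{s^2=t^3\}$;*

*(b) $N$ is a small disc in a line $t=\mathrm{const}\neq0$, centred at a root of $s^2=t^3$.*

*Proof.* The space $p^{-1}(N)$ retracts onto an irreducible fibre, on which $\mathcal O(P_k-O)$ has degree zero. So this line bundle comes from a class
$$\beta_k\in H^1(p^{-1}(N),\mathcal O)=H^0(N,R^1p_*\mathcal O).$$
Since $\sum\omega^k=0$, the bundle $\mathcal U$ is induced by $\beta=\sum\omega^k\beta_k$ through $\mathbb C\to E$.

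On a smooth fibre $Z$, the automorphism $\alpha(x,y)=(\omega x,y)$ multiplies $dx/y$ by $\omega$. So $(\alpha^{-1})^*$ acts on $H^1(Z,\mathcal O)$ by $\omega$, and it preserves the lattice $H^1(Z,\mathbb Z)$. As $P_k=\alpha^k(P_0)$, we get $\beta_k\equiv\omega^k\beta_0$ modulo this lattice. Therefore
$$\beta|_Z\equiv(1+\omega^2+\omega^4)\beta_0=0 .$$

In case (a), $\beta$ is thus an integral class and induces the trivial bundle. In case (b), $\beta$ gives a monodromy-invariant lattice vector over the punctured disc. The monodromy is $\zeta\ne1$ and $R^1p_*\mathcal O$ is a line bundle, so $\beta=0$. ∎

Normalize the trivializations in (a) by the zero section. They identify the fibres of $p\pi$ with $E\times E$, the first factor being the fibre of $\pi$. A holomorphic map $E\to E$ fixing $0$ is multiplication by an element of $\Lambda$. So two such trivializations differ by a locally constant upper triangular matrix. Thus $\mathcal U$ is a flat torus bundle over $\{s^2\neq t^3\}$.

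The region $\{1<|s|<2\}\times\Delta$ retracts onto its slice $t=0$. Over this region $\mathcal U$ is therefore the product of that slice with $\Delta$. On the slice, (1) and (2) give a global first coordinate $\varphi$. We use the resulting splitting of a base fibre, in which the monodromy around the annulus is $\operatorname{diag}(1,\zeta^2)$.

For $t\neq0$, the monodromies around the two roots of $s^2=t^3$ then have the form
$$R_j=\begin{pmatrix}1&m_j\\0&\zeta\end{pmatrix}\quad(j=1,2),\qquad R_1R_2=\operatorname{diag}(1,\zeta^2).$$

**Lemma 4.** *For small $t\neq0$ we have $(m_1,m_2)\ne(0,0)$.*

*Proof.* Otherwise the first coordinate trivializes $\mathcal U|_{S_t}$ off the two cuspidal fibres. The Chern class is then a combination of the classes of these two irreducible curves. They are principal divisors, so the Chern class vanishes.

But by (2) the Chern class has degree $-2+(1+\omega)\neq0$ on the sphere $C_1$. Since $t$ is a submersion, this sphere can be isotoped into $S_t$. This is a contradiction. ∎

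### 3.3 The outer piece

Put
$$R_3=\begin{pmatrix}1&0\\1&\zeta^{-1}\end{pmatrix},\qquad R_4=\begin{pmatrix}1&0\\-\zeta&\zeta^{-1}\end{pmatrix}.$$
Then $R_1R_2R_3R_4=1$. Extend the flat bundle from the annulus to $\{1<|s|\le\infty\}\setminus\{\pm3\}$, with monodromies $R_3,R_4$ at the two punctures.

Since $1-\zeta^{-1}$ is a unit of $\Lambda$, each of $R_3,R_4$ is conjugate to $\operatorname{diag}(1,\zeta^5)$ by a lower triangular unipotent matrix over $\Lambda$. So we can fill in the fibre over $\pm3$ using the local model
$$E\times\bigl(\text{minimal resolution of }y^2=x^3+(s\mp3)^5\bigr).\tag{3}$$
The singularity resolved here is an $E_8$ point. The zero section extends over (3).

All these lower triangular matrices preserve the first coordinate. Hence **the first coordinate is a holomorphic map from the whole outer piece to $E$.**

Glue the product of the outer piece with $\Delta$ to $\mathcal U$ over $\{1<|s|<2\}\times\Delta$. We obtain a complex manifold that is proper over $\mathbb P^1\times\Delta$ and submersive over $\Delta$. Its fibres over $\Delta$ are compact threefolds $X'_t\to\mathbb P^1$ with a section.

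For $t\ne0$, let $\rho$ be the rank two complex local system with monodromies $R_1,\dots,R_4$. Let $e_1,e_2$ be the standard basis. The only lines preserved by $\operatorname{diag}(1,\zeta^2)$ are the two axes, so Lemma 4 gives:

> **(∗)** The only line preserved by $R_1,R_2$ is $\mathbb Ce_1$. The only line preserved by $R_3,R_4$ is $\mathbb Ce_2$. In particular $\rho$ is irreducible.

### 3.4 The null-homologous Hopf surface

Let $D_j=\pi^{-1}(C_j)\subset X'_0$. The surface $D_1$ is a principal elliptic bundle over $\mathbb P^1$ with nonzero Chern class. It is therefore a Hopf surface [BHPV, V.5].

The map (1) for the divisor (2) agrees over the annulus with the first coordinate of the outer piece. They glue to a holomorphic map
$$\varphi:X_0'\setminus(D_1\cup D_2)\to E.$$
By (1), $\varphi^*dw$ is a closed logarithmic one-form, with residues proportional to $1$ along $D_1$ and $1+\omega$ along $D_2$. Taking its differential as a current gives
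$$[D_1]+(1+\omega)[D_2]=0\quad\text{in }H^2(X_0',\mathbb C).$$
The classes $[D_j]$ are real and $1+\omega$ is not. Hence $[D_1]=[D_2]=0$ in real cohomology.

### 3.5 The canonical bundle

Let $g=(s^2-t^3)(s^2-9)^5$. In flat coordinates $w_1,w_2$ on the regular fibres, consider
$$\Omega=g^{-1/6}\,ds\wedge dw_1\wedge dw_2 .$$
The determinant of the monodromy is the monodromy of $y^2=x^3+g$. On that family, $dx/y$ is a constant multiple of $g^{-1/6}dw$. So $\Omega$ is single-valued. It is regular and nonzero over $s=\infty$, because $\deg g=12$.

On the inner piece and on the models (3), $\Omega$ is a unit times $dw\wedge dx\wedge ds/y$, where $dw$ is the invariant form along $E$. The form $dx\wedge ds/y$ extends without zeros to the minimal resolution of a rational double point. So $\Omega$ trivializes the canonical bundle of $X'_t$ for every $t$.

### 3.6 The universal cover

For $t\neq0$, the union of the regular fibres has fundamental group $\Lambda^2\rtimes\pi_1(\mathbb P^1\setminus4\text{ points})$. This group surjects onto $\pi_1(X'_t)$. The second factor dies because the section extends over $\mathbb P^1$. So $\pi_1(X_t')$ is a quotient of
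$$\Lambda^2\Big/\sum_j(R_j-1)\Lambda^2=\Lambda/(m_1,m_2).$$
By Lemma 4 it is finite. It is generated by loops in a fibre of $\pi$.

Let $(X_t)$ be the universal cover of the family $(X'_t)$. Its fibres are compact and simply connected, and have trivial canonical bundle.

The preimage $D\subset X_0$ of $D_1$ is connected, since $D_1$ contains fibres of $\pi$. It is again a Hopf surface. Its class vanishes in real cohomology, hence in the torsion-free group $H^2(X_0,\mathbb Z)$.

Suppose $h$ were an sG metric on $X_0$, with $\partial h^2=\bar\partial\psi$ for a $(3,1)$-form $\psi$. Then $h^2-\psi-\bar\psi$ would be closed and have positive integral over $D$. This is impossible.

Also, $\mathcal O(D)$ is a nontrivial line bundle with zero Chern class. So $h^{0,1}(X_0)>0=b_1(X_0)$, and $E_1\ne E_\infty$.

It remains to prove part 1 of Theorem A.

## 4. The nearby fibres satisfy the ∂∂̄-lemma

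Put $t=\tau^2\neq0$. The singular fibres lie over $s_1,\dots,s_4=\tau^3,-\tau^3,3,-3$. Let $B_\tau\to\mathbb P^1$ be the cyclic cover
$$\eta^6=\frac{s^2-\tau^6}{s^2-9},\tag{4}$$
with Galois group $G=\mathbb Z/6$.

Lift the zero section to $X_t$. Off the $s_j$, the threefold $X_t$ is then a flat torus bundle with monodromy $\rho$, whose fibre is a finite cover of $E\times E$. Each $R_j$ has order six, so the pullback of this bundle extends to a $G$-equivariant flat torus bundle $Y\to B_\tau$.

The natural $G$-invariant map $Y\dashrightarrow X_t$ is meromorphic. Indeed, by Lemma 3(b) and (3), near a singular fibre $X_t'$ is the product of $E$ with a smooth model of $y^2=x^3+z^k$. Here $z$ is a local coordinate on $\mathbb P^1$ and $k\in\{1,5\}$. After the base change $z=u^6$, the flat trivialization is $(x,y)=(u^{2k}x_1,u^{3k}y_1)$, which is meromorphic. So the map to $X'_t$ is meromorphic, and hence so is its lift to the finite cover $X_t$.

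By Lemmas 1 and 2, it suffices to prove the $\partial\bar\partial$-lemma for the complexes
$$A\bigl(B_\tau,\textstyle\bigwedge^aV\otimes\bigwedge^b\bar V\bigr)^G,\qquad V=\rho^*,\quad 0\le a,b\le2 .$$
The character $\det\rho$ is unitary. So the cases $a,b\in\{0,2\}$ follow from Hodge theory with unitary coefficients on a compact curve. The five remaining local systems are isomorphic to
$$\rho,\quad\bar\rho,\quad\rho^*,\quad\bar\rho^{\,*},\quad\rho\otimes\bar\rho.\tag{5}$$
This list is closed under duality and conjugation.

**Proposition 5.** *For every $W$ in (5) and every small $\tau\ne0$, we have $H^0(B_\tau,\mathcal O(W))^G=0$.*

Grant this for the moment, and write $h^{p,q}=\dim H^q(B_\tau,\Omega^p\otimes W)^G$. Then $h^{0,0}=0$, and $h^{1,1}=0$ by Serre duality. Each $R_j$ fixes a subspace of half the rank of $W$. Computing the invariant Euler characteristic on $\mathbb P^1$ gives
$$h^{0,0}-h^{1,0}-h^{0,1}+h^{1,1}=-2\operatorname{rk}W+\sum_{j=1}^4\dim W^{R_j}=0 .$$
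So all four numbers vanish. By conjugation the invariant $\partial$-cohomology vanishes too. The five complexes are therefore sums of squares, and Theorem A follows.

### Proof of Proposition 5

**Step 1. Extension to $\tau=0$.** Degenerate the line to the surface
$$Q=\{s\xi=\tau^3\}\subset\mathbb P^1\times\mathbb P^1\times\Delta.$$
Its central fibre has an outer component $\xi=0$ and an inner component $s=0$. The four branch points become the disjoint sections $\xi=\pm1$ and $s=\pm3$.

Let $\mathcal B\to Q$ be the normalized cover (4). Near the node, the right side of (4) is $s^2$ times a unit. So there $\mathcal B$ consists of two copies of $\{ab=\tau\}$, with $s=a^3$ and $\xi=b^3$. Elsewhere it is branched only along the four sections. Thus $\mathcal B$ is smooth, and its central fibre is a reduced nodal curve
$$B_0=B^{\rm in}\cup B^{\rm out}.$$
Both pieces are smooth. Both are connected, since they contain totally ramified points.

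The local system of the total family, pulled back to $\mathcal B$, is defined off the four ramification curves and $B^{\rm in}$. Its monodromy around the ramification curves is trivial. A small loop around $B^{\rm in}=\{a=0\}$ near a node winds three times around $s=0$ inside the region $|s|^2>|t|^3$. Its monodromy is $\operatorname{diag}(1,\zeta^2)^3=1$. So $W$ extends to a $G$-equivariant local system on $\mathcal B$.

Apply Grauert's semicontinuity theorem to the invariant direct image of $\mathcal O(W)$ on $Q$. The set of $\tau\in\Delta$ with $H^0(B_\tau,\mathcal O(W))^G\ne0$ is closed and analytic. It remains to show that it is not all of $\Delta$.

**Step 2. The systems of rank two.** Suppose it is all of $\Delta$. Then over some open set of values $\tau\neq0$ there is a holomorphic family of nonzero invariant sections. View it as a multivalued $\mathbb C^2$-valued function $\sigma(s,\tau)$ whose monodromy does not depend on $\tau$. Near $s_j$, in an eigenbasis of the local monodromy,
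$$\sigma=\bigl(g_1,\ (s-s_j)^{\alpha_j}g_2\bigr)$$
with $g_1,g_2$ holomorphic. Two of the exponents $\alpha_j$ equal $1/6$ and two equal $5/6$.

By the irreducibility in (∗), the Wronskian $\det(\sigma,\partial_s\sigma)\,ds$ is not identically zero for any $\tau$. Its sixth power is a rational section of $K_{\mathbb P^1}^6$, so its orders add up to $-2$. Its order at $s_j$ is at least $\alpha_j-1$, and $\sum(\alpha_j-1)=-2$. Hence it has no zeros away from the $s_j$, and $g_1g_2\neq0$ at each $s_j$.

It follows that
$$v=-\frac{\det(\sigma,\partial_\tau\sigma)}{\det(\sigma,\partial_s\sigma)}\,\frac{\partial}{\partial s}$$
is a single-valued holomorphic vector field on $\mathbb P^1\setminus\{s_j\}$. Near $s_j$ its coefficient is $-\partial_\tau f/\partial_sf$, where $f=(s-s_j(\tau))^{\alpha_j}g_2/g_1$. This extends holomorphically across $s_j$, with value $s_j'(\tau)$.

So the coefficient of $v$ is a polynomial in $s$ of degree at most two. It vanishes at $\pm3$, so it is even. But it takes the values $\pm3\tau^2$ at $\pm\tau^3$. This is a contradiction.

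**Step 3. The system $\rho\otimes\bar\rho$.** We show that it has no nonzero invariant holomorphic section on $B_0$.

On $B^{\rm in}$ the equivariant local system $\rho$ has monodromy group $\langle R_1,R_2\rangle$. On $B^{\rm out}$ it has monodromy group $\langle R_3,R_4\rangle$. By (∗), on either component it is a nonsplit extension of two distinct unitary characters. Twisting by a unitary character does not change $\rho\otimes\bar\rho$. So on that component we may assume the extension is
$$0\to L\to\rho\to\mathbb C\to0,$$
with $L$ unitary and nontrivial as an equivariant local system.

Let $\sigma$ be an invariant holomorphic section of $\rho\otimes\bar\rho$ on this component. Its image in the quotient $\mathbb C\otimes\mathbb C$ is a constant.

Suppose the constant is nonzero, say $1$. The two partial projections of $\sigma$ are invariant holomorphic sections $u$ of $\rho$ and $u'$ of $\bar\rho$, both lifting $1$. Then $u-\overline{u'}$ is a harmonic section of the unitary flat bundle $L$ on a compact curve, so it is flat. Thus $u$ is both holomorphic and antiholomorphic, hence flat. It splits the extension, a contradiction.

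So the constant is zero, and $\sigma$ has an image in the next graded piece $L\oplus\bar L$. Holomorphic sections of unitary flat bundles are flat, and $L,\bar L$ have no nonzero invariant flat sections. So this image vanishes too. Hence $\sigma$ is a constant section of $L\otimes\bar L$.

By (∗), an invariant section on $B_0$ is therefore a constant multiple of $e_1\otimes\bar e_1$ on $B^{\rm in}$, and of $e_2\otimes\bar e_2$ on $B^{\rm out}$. At a node, $e_1$ and $e_2$ span the two distinct eigenlines of the stabilizer. The two restrictions can agree there only if both vanish.

This proves Proposition 5 and Theorem A. ∎

## 5. Proof of Theorem B

### The underlying manifold

Choose a totally real number field $k$ of degree $r$, with embeddings $\sigma_1,\dots,\sigma_r$. Let $U$ be its group of totally positive units. Choose $H\in SL_2(\mathbb Z)$ with eigenvalues $e^{\pm a}$, $a>0$. The group $U\times\mathbb Z$ acts on $\mathcal O_k\otimes\mathbb Z^2$, with $1\in\mathbb Z$ acting by $H$. Hence it acts on the torus
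$$T=\mathbb C^{2r}/(\mathcal O_k\otimes\mathbb Z^2\otimes\mathbb Z[i]).$$
In suitable coordinates $w_{j,\pm}$, $1\le j\le r$, the element $(\epsilon,n)$ acts by $\sigma_j(\epsilon)e^{\pm na}$.

Use coordinates $z_0,\dots,z_{r-1}$ on $\mathbb C^r$, and put $z_r=-(z_1+\dots+z_{r-1})$. By Dirichlet's unit theorem,
$$(\epsilon,n)\mapsto-\bigl(na,\log\sigma_1(\epsilon),\dots,\log\sigma_{r-1}(\epsilon)\bigr)$$
identifies $U\times\mathbb Z$ with a lattice $\Gamma\subset\mathbb R^r$.

Let $X$ be the flat $T$-bundle over $B=\mathbb C^r/(\Gamma+2\pi i\mathbb Z^r)$ in which $2\pi i\mathbb Z^r$ acts trivially. The forms
$$e_{j,\pm}=e^{z_j\pm z_0}dw_{j,\pm},\qquad f_{j,\pm}=e^{z_j\pm z_0}d\bar w_{j,\pm}$$
are globally defined. Together with the $dz_j,d\bar z_j$, $0\le j<r$, they form a frame of complex one-forms.

Define $X_t$ by declaring the following forms to be of type $(1,0)$:
$$\phi_0=dz_0-t^2d\bar z_0,\qquad\phi_j=dz_j-t\,d\bar z_j\quad(1\le j<r),$$
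$$\theta_{j,\pm}=e_{j,\pm}-d\bar z_j\mp t\,d\bar z_0\quad(1\le j<r),\qquad\theta_{r,\pm}=e_{r,\pm}.$$
For $|t|<1$ these forms and their conjugates form a frame.

### The fibres with $t\neq0$

For $j<r$ we have, modulo the $\phi$'s,
$$\theta_{j,\pm}\equiv e^{z_j\pm z_0}\,dw'_{j,\pm},\qquad w'_{j,\pm}=w_{j,\pm}+t^{-1}e^{-(z_j\pm z_0)} .$$
Put $w'_{r,\pm}=w_{r,\pm}$. The substitution $w\mapsto w'$ descends to a diffeomorphism of $X$. It identifies $X_t$ with the flat $T$-bundle over the complex torus $B_t$ defined by the $\phi_j$.

These coordinates depend holomorphically on $t$. So the forms $\phi,\theta,dt$ define an integrable structure on $X\times\Delta$ for $t\neq0$, and by continuity everywhere. The wedge product of all the $\phi$'s and $\theta$'s is closed on $X_t$ for $t\ne0$, because the exponents $z_j\pm z_0$ add up to zero. By continuity it is closed for $t=0$. We thus have a holomorphic family with trivial canonical bundles.

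Apply Lemma 1 to $X_t\to B_t$. The coefficient systems are sums of finitely many flat line bundles with connection forms $\mu=\sum_{j<r}n_jdz_j$, $n_j\in\mathbb Z$. Such a bundle is holomorphically trivial exactly when $\mu^{0,1}$ lies in the lattice $(2\pi iH^1(B,\mathbb Z))^{0,1}$.

If $\mu\ne0$, then $\mu^{0,1}$ is nonzero for $t\neq0$ and tends to zero with $t$. So for small $t\neq0$ the bundle is a nontrivial element of $\operatorname{Pic}^0(B_t)$, and it has no Dolbeault cohomology. These local systems are real, so they have no $\partial$-cohomology either.

The summands with $\mu=0$ are translates of $A(B_t)$. Hence $X_t$ satisfies the $\partial\bar\partial$-lemma.

### The central fibre

Let $\mathcal R\subset A(X_0)$ consist of the forms with constant coefficients in the frame $dz,d\bar z,e,f$. The operator $d$ multiplies each monomial by a constant combination of the $dz_j$. So $\mathcal R$ is a subcomplex.

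The vector fields of the dual frame preserve Lebesgue measure. Averaging the coefficients is therefore a chain retraction $A(X_0)\to\mathcal R$. It preserves the Hodge filtration $F$, since $F^p$ is the $p$-th power of the ideal generated by the forms $dz_j,\theta_{j,\pm}\in\mathcal R$. So $\mathcal R$ is a filtered direct summand.

For $1\le j<r$ put $M_j=\langle d\bar z_j,e_{j,+},e_{j,-}\rangle$. Then $F^1M_j=\langle\theta_{j,+},\theta_{j,-}\rangle$. Put
$$u=e_{r,+}\wedge f_{1,+}\wedge\dots\wedge f_{r,+},\qquad S=M_1\wedge\dots\wedge M_{r-1}\wedge u .$$
We have $du=(dz_r+(r+1)dz_0)\wedge u$.

Decompose $\mathcal R$ according to the degree in each $M_j$ and the monomial in $d\bar z_0,e_{r,\pm},f_{j,\pm}$. This decomposition respects $d$ and $F$. So
$$\mathcal K=\textstyle\bigwedge\langle dz_0,\dots,dz_{r-1}\rangle\wedge S$$
is a filtered direct summand of $A(X_0)$. It has two properties:

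- $F^{r+2}\mathcal K^{2r+1}=0$.
- $d$ is injective on $\mathcal K^{2r}=S$. Indeed, it multiplies each monomial of $S$ by a one-form whose $dz_0$-coefficient is at least $(r+1)-(r-1)=2$.

Consider
$$x=\sum_{\varepsilon\in\{\pm1\}^{r-1}}\frac{\varepsilon_1\cdots\varepsilon_{r-1}}{r+1+\sum\varepsilon_j}\;e_{1,\varepsilon_1}\wedge\dots\wedge e_{r-1,\varepsilon_{r-1}}\wedge u\ \in F^1S .$$
Since $z_1+\dots+z_r=0$ and $e_{j,+}-e_{j,-}=\theta_{j,+}-\theta_{j,-}$,
$$dx=dz_0\wedge\bigwedge_{j=1}^{r-1}(\theta_{j,+}-\theta_{j,-})\wedge u\ \in F^{r+1}.$$
So $x$ defines a class in $E_r^{1,2r-1}$. Modulo $F^2$ we have $x\equiv c\,d\bar z_1\wedge\dots\wedge d\bar z_{r-1}\wedge u$, where
$$c=\sum_\varepsilon\frac{\varepsilon_1\cdots\varepsilon_{r-1}}{r+1+\sum\varepsilon_j}=\int_0^1y^r(y-y^{-1})^{r-1}dy=\frac{(-1)^{r-1}}{2r}.$$
Thus $x\notin F^2$.

If $d_r[x]=0$, then $dx\in d(F^2S)+F^{r+2}\mathcal K^{2r+1}$. By the two properties above this forces $x\in F^2$, a contradiction. Hence $d_r[x]\neq0$. ∎

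## 6. Proof of Theorem C

### The threefolds

The matrix $H=\begin{pmatrix}i&-1\\1&0\end{pmatrix}$ acts on $T=\mathbb C^2/\mathbb Z[i]^2$ with eigenvalues $\lambda^{\pm1}$, where $\lambda=i(1-\sqrt5)/2$. Note that $\bar\lambda=-\lambda$. Write $\lambda=e^{2\pi i\ell}$, so that $\operatorname{Im}\ell>0$.

Consider period matrices
$$Z=\begin{pmatrix}\tau&\varepsilon\\\varepsilon&i\end{pmatrix}\quad\text{near}\quad Z_0=\operatorname{diag}(\ell,i).$$
Let $\vartheta(z)=\vartheta(z;Z)$ be Riemann's theta function, and let $C_Z$ be its divisor in $\mathbb C^2/(\mathbb Z^2+Z\mathbb Z^2)$. For $\varepsilon=0$, the function factors as $\vartheta(z_1;\tau)\vartheta(z_2;i)$, and $C_Z$ is a union of two elliptic curves meeting in a node. For small $\varepsilon\ne0$, $C_Z$ is a smooth curve of genus two whose Jacobian is the ambient torus.

Let $X_Z\to C_Z$ be the flat $T$-bundle in which the period $Ze_1$ acts by $H$, and $e_1,e_2,Ze_2$ act trivially. Let $L_\nu$ be the rank one local system whose sections are multiplied by $\nu$ along $Ze_1$ and are periodic along the other three periods.

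By Lemma 1, $A(X_Z)$ is $E_1$-isomorphic to a sum of translates of the complexes $A(C_Z,L_\nu)$, with
$$\nu\in\{1,\ \lambda^{\pm1},\ -\lambda^{\pm1},\ -\lambda^{\pm2},\ -1\}.$$
Each of these values occurs. The summands with $\nu=1$ satisfy the $\partial\bar\partial$-lemma. From now on let $\nu=e^{2\pi in}\ne1$.

### Hodge numbers

The bundle $L_\nu$ is holomorphically trivial exactly when $ne_1\in\mathbb Z^2+Z\mathbb Z^2$. At $Z_0$ this means $\nu\in\lambda^{\mathbb Z}$, which in our list gives only $\nu=\lambda^{\pm1}$. For these two values, and $Z$ near $Z_0$, it forces $Z=Z_0$.

So for small $\varepsilon\neq0$ every $L_\nu$ is holomorphically nontrivial. Its Hodge numbers are $h^{0,0}=h^{1,1}=0$ and $h^{1,0}=h^{0,1}=1$. The Hodge numbers of $X_Z$ are therefore constant, and $E_1=E_\infty$.

By (F2), $X_Z$ satisfies the $\partial\bar\partial$-lemma exactly when the lines $F^1$ and $\bar F^1$ in the plane $H^1(C_Z,L_\nu)$ are distinct for all $\nu$. This condition is unchanged by $\nu\mapsto\bar\nu$. It is also unchanged by $\nu\mapsto\nu^{-1}$, since Poincaré duality replaces both lines by their annihilators. So we need only consider $\nu=\lambda,-\lambda^2,-1$.

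### Periods

Let $c=(1+\ell)/2$, a zero of $\vartheta(\,\cdot\,;\ell)$. Remove a disc around the node from the component $\{z_1=c\}$ of $C_{Z_0}$. The resulting one-holed torus deforms to a subsurface $\Sigma\subset C_Z$. Its homology has a basis of loops that lift to paths with displacements $e_2$ and $Ze_2$.

The system $L_\nu$ is trivial on $\Sigma$ and nontrivial on its complement. Hence $H^2(C_Z,\Sigma;L_\nu)=0$. Restriction $H^1(C_Z,L_\nu)\to H^1(\Sigma,\mathbb C)=\mathbb C^2$ is therefore surjective, and so bijective.

Consider the $L_\nu$-valued holomorphic one-form
$$\psi_\nu=\operatorname{Res}\frac{\vartheta(z-ne_1)}{\vartheta(z)}\,dz_1\wedge dz_2=\frac{\vartheta(z-ne_1)}{\partial_1\vartheta(z)}\,dz_2 .$$
Its period vector $\Pi_\nu(Z)\in\mathbb C^2$ on the two loops is holomorphic in $Z$ near $Z_0$. When they are nonzero, $\Pi_\nu$ spans $F^1$ and $\overline{\Pi_{\bar\nu}}$ spans $\bar F^1$.

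If $\nu\notin\lambda^{\mathbb Z}$, then at $Z_0$ the form $\psi_\nu|_\Sigma$ is a nonzero constant times $dz_2$. So $\Pi_\nu(Z_0)$ is a nonzero multiple of $(1,i)$. In particular $F^1\ne\bar F^1$ near $Z_0$ for $\nu=-\lambda^2$ and $\nu=-1$.

For $\nu=\lambda$, put $\tau=\ell+\varepsilon^2v$ with $|v|\le1$, and $u=Ze_1-\ell e_1=(\varepsilon^2v,\varepsilon)$. By quasi-periodicity, $\vartheta(z-\ell e_1)$ is a nonzero constant times $e^{2\pi iz_1}\vartheta(z+u)$. Along the two paths we have
$$\vartheta=0,\qquad z_1=c+O(\varepsilon),\qquad dz_1=O(\varepsilon),\qquad\partial_2^2\vartheta=O(\varepsilon),$$
where the estimates follow from the factorization at $\varepsilon=0$. Taylor's formula and the relation $\partial_1\vartheta\,dz_1+\partial_2\vartheta\,dz_2=0$ give
$$e^{2\pi iz_1}\frac{\vartheta(z+u)}{\partial_1\vartheta}\,dz_2=e^{2\pi ic}\bigl(\varepsilon^2v\,dz_2-\varepsilon\,dz_1\bigr)+O(\varepsilon^3).$$
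The periods of $dz_2$ are $(1,i)$, and those of $dz_1$ are $(0,\varepsilon)$. After rescaling by nonzero factors we obtain
$$\Pi_\lambda=(v,\ iv-1)+O(\varepsilon),\qquad\overline{\Pi_{\bar\lambda}}=(1,-i)+O(\varepsilon).$$

The determinant of these two vectors is real-analytic in $(v,\varepsilon)$, and it equals $1-2iv$ at $\varepsilon=0$. By the implicit function theorem, for a fixed small $\varepsilon\ne0$ it has an isolated zero $v_0$ near $-i/2$. The threefolds $X_Z$ with this $\varepsilon$ and $v=v_0+t$ form the required family. ∎

## 7. Proof of Corollary D

By Theorem B, (F1) and complex conjugation, every even zigzag occurs up to translation in a limit of $\partial\bar\partial$-manifolds.

On the central fibre of Theorem C we have $F^1=\bar F^1$ in $H^1(C_Z,L_\lambda)$. So odd zigzags with $p+q-k=1$ and with $p+q-k=-1$ both occur there. By the Künneth formula, the $j$-th power of that family has odd zigzags with $p+q-k=\pm j$. The case $p+q-k=0$ is given by the constants. Hence every zigzag occurs up to translation.

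Decompose $D$ into zigzags and squares. Let $(M_t)$ be a product of the above families such that $A(M_0)$ contains a translate of each zigzag of $D$. For large $m$, each zigzag of $D[m,m]$ is obtained from one in $A(M_0)$ by a translation $(a,b)$ with $a,b\ge1$.

Let $T$ be a complex torus of such large dimension that each of these $h^{a,b}(T)$ exceeds $\dim D$. Put $X_t=M_t\times T$. By (F1) and (F2), $X_t$ satisfies the $\partial\bar\partial$-lemma for $t\ne0$, and $A(X_0)$ contains all the zigzags of $D[m,m]$ with the required multiplicities.

Finally, $\partial\bar\partial$ has infinite rank on $A^{p,q}(X_0)$ whenever $0\le p,q<\dim X_0$. So for $m$ and $\dim T$ large, the squares of $D[m,m]$ occur as well. ∎
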